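\documentclass[11pt,oneside]{article}
\usepackage{amssymb,amsmath}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\bad}{\mathbf{Bad}}
\newcommand{\mad}{\mathbf{Mad}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\eop}{\hspace*{\fill}$\boxtimes$\par\medskip}
\newcommand{\stage}[1]{\medskip\noindent{\em Stage #1.}}

\newtheorem{theorem}{Theorem}
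\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Multiplicatively badly approximable numbers\\ on fractals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be a prime. Badziahin and Velani proved that the real numbers $\alpha$ with
$\liminf_{q\to\infty} q\cdot\log q\cdot\log\log q\cdot|q|_p\cdot\|q\alpha\|>0$ form a set of
full dimension, and conjectured that the factor $\log\log q$ is superfluous. We show that it
can be dropped even when $\alpha$ is confined to a fractal. The resulting set has full
dimension in every self-similar subset of the line, and in every Ahlfors regular set of
dimension greater than $39/64$. In particular, it is Cantor winning. The results hold for
arbitrary pseudo-absolute values, and for countably many of them at once.
\end{abstract}

\section{Introduction}

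This paper is concerned with the following question.

\begin{itemize}
\item[] {\em Are the multiplicatively badly approximable numbers of the mixed Littlewood
problem as hard to avoid as the ordinary badly approximable numbers? For instance, does the
middle third Cantor set contain any?}
\end{itemize}

\subsection{The classical setup: $\bad$ on fractals}

Write $\|x\|$ for the distance from $x$ to $\ZZ$ and $\dim$ for Hausdorff dimension. We deal
with two kinds of fractals. A closed set $K\subset\RR$ is {\em Ahlfors regular} of dimension
$\delta>0$ if it is the support of a non-zero measure which gives mass $\asymp r^\delta$ to
$[x-r,x+r]$ for all $x\in K$ and $0<r\le1$. In that case $\dim K=\delta$. A compact set
$K\subset\RR$ with more than one point is {\em self-similar} if it is the union of its images
under finitely many contracting similarities. No separation condition is imposed. The interval
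$[0,1]$ is of both kinds.

The set $\bad:=\{\alpha\in\RR:\liminf_{q\to\infty}q\|q\alpha\|>0\}$ is Lebesgue null, but it is
large in each of the following senses.
\begin{itemize}
\item[] {\bf[B1]} \ $\dim\bad=1$ (Jarn\'{\i}k \cite{Ja}).
\item[] {\bf[B2]} \ Countably many diffeomorphic images of $\bad$ intersect in a set of
dimension one (Schmidt \cite{Sch}).
\item[] {\bf[B3]} \ $\dim(K\cap\bad)=\dim K$ for every Ahlfors regular set $K$
(Kleinbock \& Weiss \cite{KW}; Kristensen, Thorn \& Velani \cite{KTV}).
\end{itemize}
All three follow from the fact that $\bad$ is absolutely winning; see \cite{McM,BFKRW}.

\subsection{The mixed setup and the set $\mad_\DDD$}

Throughout, $\DDD=(d_k)_{k\ge1}$ denotes a sequence of integers $d_k\ge2$. Put $D_0:=1$,
$D_k:=d_1\cdots d_k$ and
$$
|q|_\DDD:=\min\{D_k^{-1}\;:\;D_k\mid q\}\qquad(q\in\NN).
$$
If every $d_k$ equals a prime $p$, this is the $p$-adic absolute value. For a positive function
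$f$ let
$$
\mad_\DDD(f):=\Big\{\alpha\in\RR\;:\;\liminf_{q\to\infty}\,f(q)\cdot q\cdot|q|_\DDD\cdot
\|q\alpha\|>0\Big\}.
$$
We write $\mad_\DDD^\lambda$ for this set when $f(q)=(\log q)^\lambda$, and we put
$\mad_\DDD:=\mad^1_\DDD$.

The Mixed Littlewood Conjecture of de Mathan \& Teuli\'e \cite{MT} asserts that $\mad_\DDD^0$ is
empty. In the $p$-adic case Einsiedler \& Kleinbock \cite{EK} proved that it has dimension zero.
Badziahin \& Velani \cite{BV} proposed $\mad_\DDD$ as the true counterpart of $\bad$. For bounded
$\DDD$ they conjectured that
\begin{itemize}
\item[] {\bf[ML1]} \ $\mad_\DDD^\lambda=\emptyset$ for $\lambda<1$;
\item[] {\bf[ML2]} \ $\dim\mad_\DDD^\lambda=1$ for $\lambda\ge1$.
\end{itemize}
Bugeaud \& Moshchevitin \cite{BM} had reached $\lambda=2$ in the $p$-adic case. The main theorem
of \cite{BV} is that, for every $\DDD$,
\begin{equation}\label{eq_BV}
\dim\mad_\DDD(\log q\cdot\log\log q)=1 .
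\end{equation}
It is also shown there that finitely many of these sets intersect in a set of full dimension,
while the case of countably many is left open \cite[\S7]{BV}. The same factor $\log\log q$
occurs in the results of Badziahin \cite{Ba} and Fregoli \& Kleinbock \cite{FK} on Littlewood's
original problem.

For sequences of sufficiently rapid growth, Badziahin \& Harrap \cite{BH} proved that
$\mad_\DDD(f)$ is $1$-Cantor winning with $f$ tending to infinity very slowly. For arbitrary
$\DDD$, and in particular in the $p$-adic case, we know of no published improvement on
\eqref{eq_BV}.

\subsection{The set $\mad_\DDD$ on fractals}

Conjecture {\bf[ML2]} is the counterpart of {\bf[B1]}. Our aim is to obtain the counterparts of
{\bf[B2]} and {\bf[B3]} as well, at the conjectured critical weight $\log q$. Fractals bring a
difficulty of their own. At each scale there are about $\log q$ intervals to avoid, each of
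relative length about $1/f(q)$. In a set of dimension $\delta$ such an interval may carry
relative mass $f(q)^{-\delta}$. Adding up these masses therefore calls for
$f(q)\gg(\log q)^{1/\delta}$. Our main result shows that on self-similar sets, however thin, the
exponent one is enough.

\begin{theorem}\label{th1}
Let $K\subset\RR$ be a self-similar set. For each $i\in\NN$, let $\DDD_i$ be any sequence of
integers not smaller than $2$ and let $\psi_i:\RR\to\RR$ be a $C^2$ function whose derivative
does not vanish. Then
\begin{equation}\label{eq_main}
\dim\Big(K\cap\bigcap_{i=1}^\infty\psi_i^{-1}(\mad_{\DDD_i})\Big)=\dim K .
\end{equation}
\end{theorem}

The case $K=[0,1]$, $\psi_i(x)=x$ removes the factor $\log\log q$ from \eqref{eq_BV} and answers
the question of \cite{BV} on countable intersections. Here is another consequence.

\begin{corollary}\label{cor1}
Let $K\subset\RR$ be a self-similar set. The set of $\alpha\in K$ such that
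$$
\liminf_{q\to\infty}\ q\cdot\log q\cdot|q|_p\cdot\|qP(\alpha)\|>0
$$
for every prime $p$ and every non-constant $P\in\ZZ[x]$ has dimension $\dim K$.
\end{corollary}

Indeed, restrict each $P$ to each closed interval with rational endpoints on which $P'\ne0$, and
extend the restriction to a $C^2$ diffeomorphism of $\RR$. Apply the theorem to these countably
many maps, paired with all primes, and discard the algebraic numbers.

If the dimension is large enough, self-similarity and smoothness are not needed.

\begin{theorem}\label{th2}
Let $K\subset\RR$ be an Ahlfors regular set with $\dim K>39/64$. Then \eqref{eq_main} holds for
arbitrary sequences $\DDD_i$ and arbitrary bi-Lipschitz embeddings $\psi_i:K\to\RR$.
\end{theorem}

Since $39/64<\log2/\log3$, this also covers the middle third Cantor set. By a theorem of
Badziahin, Harrap, Nesharim \& Simmons \cite[\S1.2]{BHNS}, a Borel subset of $\RR$ which meets
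every Ahlfors regular set of dimension at least $1-\varepsilon$ is $\varepsilon$-Cantor winning
in the sense of \cite{BH}. Hence we obtain the following.

\begin{corollary}\label{cor2}
For every $\DDD$ and every $0<\varepsilon<25/64$, the set $\mad_\DDD$ is $\varepsilon$-Cantor
winning.
\end{corollary}

For growing sequences the weight can be lowered. Let $M_\DDD(x):=\#\{k\ge0:D_k\le x\}$.

\begin{theorem}\label{th3}
Theorems~\ref{th1} and~\ref{th2} remain true if $\mad_{\DDD_i}$ is replaced by
$\mad_{\DDD_i}(M_{\DDD_i})$ for each $i$ such that $\DDD_i$ is non-decreasing.
\end{theorem}

For $d_k=2^{2^k}$ this gives the weight $\log\log q$, in place of the weight
$\log\log q\cdot\log\log\log q$ obtained on the line in \cite[Theorem~2]{BV}.

The complete analogy with $\bad$ would be the statement
\begin{itemize}
\item[] {\bf[MW]} \ $\mad_\DDD$ is absolutely winning.
\end{itemize}
We do not prove {\bf[MW]}; see \S\ref{sec_last}. Nor do we address {\bf[ML1]}.

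As in \cite[Theorem~3]{BV}, and in the related method of Peres \& Schlag \cite{PSch}, we run a
Cantor construction and keep track only of the total number of survivors. The difference is that
the multipliers $D_k$ are not treated one at a time. The intervals attached to a long block of
them are viewed as a single small subset of a congruence cover of the modular surface, and the
uniform spectral gap prevents the survivors from gathering there. For Theorem~\ref{th2} the
argument is in the spirit of Kahale's bound \cite{Kah} for small subgraphs of Ramanujan graphs.
A spectral gap has previously been played against the codimension of a fractal by Khalil \&
L\"uthi \cite{KL} and Datta \& Jana \cite{DJ}. For Theorem~\ref{th1} we also rely on the
equidistribution theorem of B\'enard, He \& Zhang \cite{BHZ}.

\section{Preliminaries}

Let $\HH$ be the upper half plane with its hyperbolic distance, and let
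$\Gamma:=\mathrm{SL}_2(\ZZ)$. Each dilation $z\mapsto Dz$ is an isometry of $\HH$. The
{\em height} of $z=x+\ii y$ is
$$
\hgt(z):=\max_{g\in\Gamma}\mathrm{Im}\,gz=\max_{(m,r)\in\ZZ^2\setminus\{0\}}\
\frac{y}{(mx-r)^2+m^2y^2}\,.
$$
Since $\log\mathrm{Im}\,z$ is $1$-Lipschitz,
\begin{equation}\label{eq_lip}
\hgt(z')\le e^{\dist(z,z')}\hgt(z).
\end{equation}
The subgroup $\Gamma_0(N)$ of matrices whose lower left entry is divisible by $N$ has index at
most $N^2$. We give $Y_N:=\Gamma_0(N)\backslash\HH$ the hyperbolic area normalised to have mass
one. If $d\mid N$, then $z\mapsto dz$ conjugates $\Gamma_0(N)$ into $\Gamma$, and so induces a
measure preserving map $Y_N\to Y_1$. Using the standard fundamental domain of $\Gamma$ we get
\begin{equation}\label{eq_cusp}
\mathrm{area}\,\{z\in Y_N\;:\;\hgt(dz)>h\}\le1/h\qquad(d\mid N,\ h>0).
\end{equation}
The mean of a function $F$ on a probability space is denoted by $\langle F\rangle$, and
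$F_+:=\max\{F,0\}$.

\subsection{The basic strategy}

By a {\em weight} we mean a non-decreasing function $f:[1,\infty)\to[1,\infty)$ with
$f(x^2)\ll f(x)$. A weight grows at most like a power of $\log x$. The first lemma is a form of
the standard correspondence between approximation and cusp excursions \cite{Dani}.

\begin{lemma}\label{lem_dict}
Let $f$ be a weight, $\cS\subset\NN$, $0<\rho<1$ and $\alpha\in\RR$. Suppose that for some $H>0$
$$
\hgt\big(D(\alpha+\ii\rho^n)\big)\le Hf(\rho^{-n})\qquad\text{for all } n\ge1
\text{ and all } D\in\cS \text{ with } D\le\rho^{-n}.
$$
Then $f(q)\cdot m\cdot\|q\alpha\|\gg1$ for all large $q$ of the form $Dm$ with $D\in\cS$,
$m\in\NN$. In particular, if $\cS=\{D_k:k\ge0\}$ then $\alpha\in\mad_\DDD(f)$.
\end{lemma}

\pf Take $C$ with $f(x^4)\le Cf(x)$ for all $x$, and $0<c<1$ with $2cCH<1$. Put $t:=c/f(q)$ and
choose the integer $n$ so that $y:=D\rho^n$ satisfies $\rho t<m^2y\le t$. Then $y<1$, so $n\ge1$
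and $D\le\rho^{-n}$. Moreover $\rho^{-n}<q^2f(q)/(\rho c)\le q^4$ for large $q$. If
$m\|q\alpha\|\le\rho t$, then $\|q\alpha\|\le my$ and
$$
\hgt(D\alpha+\ii y)\ge\frac1{2m^2y}\ge\frac{f(q)}{2c}>CHf(q)\ge Hf(\rho^{-n}),
$$
contrary to the hypothesis. Hence $f(q)\,m\,\|q\alpha\|>\rho c$. For the last assertion take
$D=|q|_\DDD^{-1}$. \eop

We shall construct numbers satisfying the hypothesis of Lemma~\ref{lem_dict} one scale at a time.
At the scale $e^{-T}$ the relevant multipliers are those with $D\le e^T$. We sort them into the
{\em shells}
\begin{equation}\label{eq_shell}
W_j(T):=\{D\in\cS\;:\;2^j\le T+1-\log D<2^{j+1}\}\qquad(j\ge0).
\end{equation}
Note that $W_j(T)$ is empty unless $2^j\le T+1$. A weight $f$ is {\em admissible} for $\DDD$ if,
with $\cS=\{D_k:k\ge0\}$,
\begin{equation}\label{eq_adm}
\sup_{T>0}\ \sum_{j\ge0}\left(\frac{\#W_j(T)}{f(e^T)}\right)^{\gamma}<\infty\qquad
\text{for every }\gamma>0 .
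\end{equation}

\begin{lemma}\label{lem_adm}
The function $1+\log x$ is an admissible weight for every $\DDD$. If $\DDD$ is non-decreasing,
then so is $M_\DDD$.
\end{lemma}

\pf Since $d_k\ge2$, we have $\#W_j(T)\le1+2^j/\log2\le3\cdot2^j$. The first claim follows on
summing over $2^j\le T+1$.

Now let $\DDD$ be non-decreasing. Then $D_{2k}\ge D_k^2$, so $M_\DDD(x^2)\le2M_\DDD(x)$ and
$M_\DDD$ is a weight. Put $M:=M_\DDD(e^T)$ and $\Delta:=T/(2M)$. At most three non-empty shells
have $2^{j+1}>T/2$, and each has at most $M$ elements. If $D_k$ lies in one of the other shells,
then $\log D_k>T/2$ and $k<M$, so that $\log d_{k+1}\ge k^{-1}\log D_k>\Delta$. Thus the shells
with $2^{j+1}\le\Delta$ contain at most one element between them, and for
$\Delta<2^{j+1}\le T/2$
$$
\#W_j(T)\le1+2^j/\Delta\le6M\cdot2^j/T .
$$
Again \eqref{eq_adm} follows by summing a geometric series. \eop

\subsection{A Cantor framework on trees}\label{sec_frame}

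\noindent{\bf The parameters.} Let $B\ge2$ be an integer, $0<\rho<1$ and $\tau:=\log(1/\rho)$.
We consider words in the letters $1,\dots,B$ and write $|w|$ for the length of $w$. A
{\em $(B,\rho)$-tree} is a family $(x_w)$ of real numbers, indexed by the finite words, such that
for some $L\ge1$
\begin{itemize}
\item[] {\bf T1.} \ $|x_{wv}-x_w|\le L\rho^{|w|}$ for all words $w,v$;
\item[] {\bf T2.} \ $|x_w-x_{w'}|\ge L^{-1}\rho^{|w|}$ whenever $w\ne w'$ and $|w|=|w'|$.
\end{itemize}
An infinite word $\omega$ determines a point $x_\omega$, the limit of $x_w$ along its prefixes.
To a finite word we attach the point
$$
z_w:=x_w+\ii\rho^{|w|}\in\HH .
$$
A bi-Lipschitz image of a $(B,\rho)$-tree is a $(B,\rho)$-tree, possibly with a different $L$.

Suppose that $S_1,\dots,S_B$ are maps of the form $x\mapsto\rho x+\mathrm{const}$ which send some
compact interval containing $0$ to pairwise disjoint subintervals of itself. Then
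$x_{k_1\ldots k_n}:=S_{k_1}\circ\dots\circ S_{k_n}(0)$ defines a $(B,\rho)$-tree, which we call
{\em self-similar}. It satisfies
\begin{equation}\label{eq_ss}
x_{wv}=x_w+\rho^{|w|}x_v ,
\end{equation}
and $|x_v-x_{v'}|\gg\rho^l$ whenever $v$ and $v'$ differ within their first $l$ letters.

\medskip
\noindent{\bf The construction.} Let $\II$ be a non-empty collection of words of length $n$. For
$0\le j\le n$, let $\II^{(j)}$ be the collection of their prefixes of length $n-j$. Given
$1<b<B$, we say that $\II$ is {\em $b$-thick} if
\begin{equation}\label{eq_thick}
\#\II^{(j)}\le b^{-j}\,\#\II\qquad(0\le j\le n).
\end{equation}
The next lemma says that a Cantor construction succeeds as soon as every thick collection loses
only a small proportion of its members.

\begin{lemma}\label{lem_cantor}
Let $(x_w)$ be a $(B,\rho)$-tree, $1<b<B$ and $\zeta:=\frac12(1-b/B)$. Let $\cB$ be a set of
non-empty finite words such that $\#(\II\cap\cB)\le\zeta\,\#\II$ for every $b$-thick collection
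$\II$. Then the set
$$
E:=\{x_\omega\;:\;\text{no prefix of $\omega$ lies in }\cB\}
$$
has dimension at least $\sigma:=(\log b)/\tau$.
\end{lemma}

\pf Suppose that $E$ has zero $\sigma$-dimensional Hausdorff measure. Let $U$ be an interval with
$\rho^{n+1}<|U|\le\rho^n$. By T1 and T2, the words $\omega$ with $x_\omega\in U$ have only $O(1)$
prefixes of length $n$. Also $b^{-n}\ll|U|^\sigma$. A suitable cover of $E$ therefore yields a
set $\cU$ of finite words such that
$$
\sum_{w\in\cU}b^{-|w|}\le\zeta
$$
and every $\omega$ with $x_\omega\in E$ has a prefix in $\cU$. The empty word is not in $\cU$,
since $\zeta<1$.

Let $\JJ_0$ consist of the empty word. Given $\JJ_{n-1}$, let $\II_n$ consist of all one letter
extensions of its members, and put $\JJ_n:=\II_n\setminus(\cB\cup\cU)$. We claim that
$\#\JJ_n\ge b\,\#\JJ_{n-1}$ for all $n\ge1$. Assume this for the indices below $n$. For
$1\le j\le n$ we have $\II_n^{(j)}\subset\JJ_{n-j}$ and
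$$
\#\II_n=B\,\#\JJ_{n-1}\ge b^j\,\#\JJ_{n-j}.
$$
So $\II_n$ is $b$-thick and $\#\II_n\ge b^n$. As $\cU$ contains at most $\zeta b^n$ words of
length $n$, we obtain $\#\JJ_n\ge(1-2\zeta)\#\II_n=b\,\#\JJ_{n-1}$, as claimed.

Thus no $\JJ_n$ is empty, and by K\"onig's lemma some infinite word has no prefix in
$\cB\cup\cU$. This contradicts the choice of $\cU$. \eop

\noindent{\bf The results.} We say that a $(B,\rho)$-tree has the {\em block property}
$\mathbf P(b,\gamma)$ if there are constants $\varepsilon,C>0$ for which the following holds. Let
$\II$ be a $b$-thick collection of words of length $n$, and let $D,N\in\NN$ satisfy
\begin{equation}\label{eq_level}
\log N\le\varepsilon\ell,\qquad\text{where}\quad\ell:=n\tau-\log D .
\end{equation}
Then, for every non-empty set $A$ of divisors of $N$ and every $h\ge1$,
\begin{equation}\label{eq_block}
\frac1{\#\II}\,\#\Big\{w\in\II\;:\;\max_{d\in A}\,\hgt(dDz_w)>h\Big\}\ \le\
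C\left(\frac{\#A}{h}\right)^{\gamma}.
\end{equation}
Note that \eqref{eq_level} forces $0\le\ell\le n\tau$. What matters in \eqref{eq_block} is that
$\#A$ stands inside the power. Treating the elements of $A$ separately would only give
$\#A\cdot h^{-\gamma}$.

\begin{proposition}\label{prop1}
Let $\frac12\le\gamma<1$ and $1<b<B$, and suppose that
\begin{equation}\label{eq_large}
\frac{\log b}{\tau}>1-\frac{25}{32}(1-\gamma).
\end{equation}
Then every $(B,\rho)$-tree has the property $\mathbf P(b,\gamma)$.
\end{proposition}

For $\gamma=\frac12$ the right hand side of \eqref{eq_large} equals $39/64$.

\begin{proposition}\label{prop2}
Let $(x_w)$ be a self-similar $(B,\rho)$-tree. There exist $b_0\in(1,B)$ and $\gamma>0$ such that,
for every $C^2$ function $\psi:\RR\to\RR$ with $\psi'>0$ and every $b\in[b_0,B)$, the tree
$(\psi(x_w))$ has the property $\mathbf P(b,\gamma)$.
\end{proposition}

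\section{Proof of Theorems~\ref{th1}--\ref{th3} modulo Propositions~\ref{prop1}
and~\ref{prop2}}\label{sec_deduce}

By Lemma~\ref{lem_adm} it suffices to prove \eqref{eq_main} with $\mad_{\DDD_i}(f_i)$ in place of
$\mad_{\DDD_i}$, where $f_i$ is any admissible weight for $\DDD_i$. Only the lower bound needs
proof. Put $\delta:=\dim K$, which is positive, and fix $0<\sigma_0<\delta$. In the setting of
Theorem~\ref{th2} we take $\sigma_0>39/64$.

\subsection{Constructing the trees}\label{sec_trees}

We first find a $(B,\rho)$-tree of points of $K$ with $(\log B)/\tau>\sigma_0$.

Let $K$ be Ahlfors regular and $\rho\le1/3$. For $x\in K$ and $0<r\le1$, a maximal
$3\rho r$-separated subset of $K\cap[x-r/2,x+r/2]$ has at least
$B:=\lfloor c_K\rho^{-\delta}\rfloor$ points, where $c_K>0$ depends only on $K$. The closed
intervals of radius $\rho r$ about these points are disjoint and lie in $[x-r,x+r]$. Iterating
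from $r=1$ gives a $(B,\rho)$-tree, and $(\log B)/\tau\to\delta$ as $\rho\to0$.

Let $K$ be self-similar. We use a well known argument; see for example \cite{PShm}. After a
translation, which can be absorbed into the $\psi_i$, we may assume that $0\in K$. Let $I$ be the
convex hull of $K$ and let $r$ be small. Compose the similarities defining $K$ in all possible
ways, stopping as soon as the ratio is at most $r$ in modulus. The resulting images of $I$ cover
$K$ and have length $\asymp r$. Every point of $K$ is within $O(r)$ of a maximal disjoint
subfamily, so such a subfamily has at least $r^{-\delta+o(1)}$ members. Each composition has
$O(\log(1/r))$ factors, so only $r^{-o(1)}$ different ratios occur. Keep the members with the most
popular ratio, and compose the corresponding maps in pairs to make the ratio positive. This gives
a self-similar $(B,\rho)$-tree in $K$ with $B\ge\rho^{-\delta+o(1)}$. Since $\mad_\DDD(f)$ is
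symmetric about $0$, we may also assume in this case that every $\psi_i'$ is positive.

In either case, fix such a tree $(x_w)$. By Proposition~\ref{prop1} with $\gamma=\frac12$, or by
Proposition~\ref{prop2}, there are $b<B$ and $\gamma>0$ such that $(\log b)/\tau>\sigma_0$ and all
of the trees $(\psi_i(x_w))$ have the property $\mathbf P(b,\gamma)$.

\subsection{Counting removed words}\label{sec_count}

Fix $i$ and drop it from the notation, so that $z_w=\psi(x_w)+\ii\rho^{|w|}$. For $H\ge1$, let
$\cB(H)$ be the set of non-empty words $w$ such that
\begin{equation}\label{eq_badword}
\hgt(Dz_w)>Hf(\rho^{-|w|})\quad\text{for some } D\in\cS \text{ with } D\le\rho^{-|w|},
\end{equation}
where $\cS=\{D_k:k\ge0\}$. Let $\II$ be a $b$-thick collection of words of length $n\ge1$, and
put $T:=n\tau$.

Cut each shell $W_j(T)$ into blocks on which $\log D$ varies by at most $\varepsilon(2^j-1)$. For
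$j\ge1$ this requires at most $\lceil2/\varepsilon\rceil$ blocks. The shell $W_0(T)$ has at most
two elements, which we take separately. Let $D$ be the least and $DN$ the greatest element of a
block. Since each $D_k$ divides $D_{k+1}$, the block has the form $\{dD:d\in A\}$, where $A$ is a
set of divisors of $N$. By \eqref{eq_shell} we have $\ell=T-\log D\ge2^j-1$, and so
\eqref{eq_level} holds. Apply \eqref{eq_block} to each block with $h=Hf(e^T)$, and use
\eqref{eq_adm}. We find that
$$
\frac{\#(\II\cap\cB(H))}{\#\II}\ \ll\ \sum_{j\ge0}\left(\frac{\#W_j(T)}{Hf(e^T)}\right)^\gamma\
\ll\ H^{-\gamma},
$$
with implied constants independent of $n$, $\II$ and $H$.

Now restore the index $i$, and choose $H_i$ so large that this proportion is at most
$2^{-i}\zeta$. Lemma~\ref{lem_cantor} applies to $\cB:=\bigcup_i\cB_i(H_i)$ and gives a set
$E\subset K$ with $\dim E>\sigma_0$. Let $\omega$ have no prefix in $\cB$, let $\alpha=x_\omega$,
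and let $w$ be the prefix of $\omega$ of length $n$. By T1, the hyperbolic distance between
$\psi_i(\alpha)+\ii\rho^n$ and $\psi_i(x_w)+\ii\rho^n$ is bounded independently of $n$. Since
$w\notin\cB_i(H_i)$, it follows from \eqref{eq_lip} and Lemma~\ref{lem_dict} that
$\psi_i(\alpha)\in\mad_{\DDD_i}(f_i)$ for every $i$. Letting $\sigma_0\to\delta$ finishes the
proof. \eop

\section{Proof of Proposition~\ref{prop1}}

In this section $p:=1/\gamma\in(1,2]$. All norms are taken on $Y_N$, and implied constants depend
only on $B,\rho,L,b$ and $\gamma$. Let $V(R)=2\pi(\cosh R-1)$ be the area of a hyperbolic disc of
radius $R$. For a function $G$ on $Y_N$, lifted to $\HH$, let $\cA_RG(z)$ be its average over the
disc of radius $R$ about $z$.

\stage{1} We record the spectral input. By the theorem of Kim \& Sarnak \cite[Appendix~2]{Kim},
the spectrum of the Laplacian on the functions of mean zero in $L^2(Y_N)$ consists of numbers
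$s(1-s)$ with $\frac12\le\mathrm{Re}\,s\le\frac{39}{64}$. On the part of the spectrum with
parameter $s$, averaging over circles of radius $t$ acts as multiplication by
$$
\varphi_s(t)=\frac1{2\pi}\int_0^{2\pi}(\cosh t+\sinh t\cos\theta)^{-s}\,d\theta ;
$$
see \cite{Iw}. For real $s$ this is convex in $s$ and invariant under $s\mapsto1-s$. Hence
$|\varphi_s(t)|\le\varphi_{25/64}(t)\ll e^{-25t/64}$ in the above range, where we used
$\cosh t+\sinh t\cos\theta\ge e^t\cos^2(\theta/2)$. It follows that the operator
$G\mapsto\cA_RG-\langle G\rangle$ has norm $\ll e^{-25R/64}$ on $L^2(Y_N)$. Its norm on
$L^1(Y_N)$ is at most $2$. By the Riesz--Thorin theorem,
\begin{equation}\label{eq_gap}
\|\cA_RG\|_p\le\|G\|_1+C_0\,e^{-\frac{25}{32}(1-\gamma)R}\,\|G\|_p ,
\end{equation}
where $C_0$ does not depend on $N$ or $R$.

\stage{2} We compare the tree with the operators $\cA_R$. By T2 there is $r=r(L)\in(0,1)$ such
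that the discs $U_w$ of radius $r$ about the points $Dz_w$ are pairwise disjoint as $w$ runs over
the words of any given length. Write $G[w]$ for the average of $G$ over $U_w$.

Let $m\in\NN$ and $R:=m\tau+L+2$. By T1, $\dist(z_w,z_{wv})\le m\tau+L$ when $|v|=m$. Thus for each
$z\in U_w$, the disjoint discs $U_{wv}$ all lie in the disc of radius $R$ about $z$. Averaging
over $z\in U_w$, we obtain for $G\ge0$
\begin{equation}\label{eq_children}
\sum_{|v|=m}G[wv]\le b^m\,(\cQ G)[w],\qquad\text{where}\quad\cQ:=\kappa\cA_R,\quad
\kappa:=\frac{V(R)}{b^m\,V(r)} .
\end{equation}
Now $\kappa\ll b^{-m}e^{m\tau}$. In view of \eqref{eq_large} and \eqref{eq_gap} we may therefore
fix $m$, independently of $N$, so large that
\begin{equation}\label{eq_Q}
\|\cQ G\|_p\le\kappa\|G\|_1+\tfrac14\|G\|_p .
\end{equation}
For $0\le j\le n$ define the positive linear functional
$$
\Sigma_j(G):=\frac{b^j}{\#\II}\sum_{w\in\II^{(j)}}G[w].
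$$
By \eqref{eq_thick} and \eqref{eq_children},
\begin{equation}\label{eq_Sigma}
\Sigma_j(1)\le1,\qquad\text{and}\qquad\Sigma_j(G)\le\Sigma_{j+m}(\cQ G)\quad
\text{if } G\ge0,\ j+m\le n .
\end{equation}

\stage{3} The operator $\cQ$ need not be a contraction, because of the term $\kappa\|G\|_1$. It
becomes one if we first cut off the bulk of $G$. Fix $M$ with $\kappa M^{1-p}\le\frac14$. For a
bounded function $G\ge0$ put $G^\sharp:=(G-M\|G\|_p)_+$. Then
$$
\|G^\sharp\|_1\le\int_{\{G>M\|G\|_p\}}G\ \le\ M^{1-p}\|G\|_p ,
$$
and so \eqref{eq_Q} gives $\|\cQ G^\sharp\|_p\le\frac12\|G\|_p$.

Let $G_0$ be the indicator function of the set of $z\in Y_N$ with $\max_{d\in A}\hgt(dz)>h/e$. By
\eqref{eq_lip}, the left hand side of \eqref{eq_block} is at most $\Sigma_0(G_0)$. By
\eqref{eq_cusp},
\begin{equation}\label{eq_G0}
\|G_0\|_p\le(e\,\#A/h)^\gamma .
\end{equation}
Define $G_{i+1}:=\cQ G_i^\sharp$, so that $\|G_i\|_p\le2^{-i}\|G_0\|_p$. Since
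$G_i\le M\|G_i\|_p+G_i^\sharp$, it follows from \eqref{eq_Sigma} that
$$
\Sigma_{im}(G_i)\le M\|G_i\|_p+\Sigma_{(i+1)m}(G_{i+1})\qquad\text{whenever }(i+1)m\le n .
$$
Let $k:=\lfloor\ell/(m\tau)\rfloor$, so that $km\le n$. Summing over $0\le i<k$ gives
\begin{equation}\label{eq_tele}
\Sigma_0(G_0)\le2M\|G_0\|_p+\Sigma_{km}(G_k).
\end{equation}

\stage{4} It remains to bound the last term. If $w\in\II^{(km)}$, then $Dz_w$ has imaginary part
$e^{km\tau-\ell}\in(\rho^m,1]$. Hence an integer translate of $U_w$ lies in a fixed compact subset
of $\HH$, and every $\Gamma$-orbit meets $U_w$ in $O(1)$ points. The same is then true of every
$\Gamma_0(N)$-orbit. The unnormalised area of $Y_N$ is $O(N^2)$, and so
$$
G_k[w]\ll N^2\|G_k\|_1\le N^2\,2^{-k}\|G_0\|_p .
$$
Choose $\varepsilon:=(\log2)/(2m\tau)$. Then \eqref{eq_level} gives $N^2\le2^{k+1}$, whence
$\Sigma_{km}(G_k)\ll\|G_0\|_p$. Together with \eqref{eq_G0} and \eqref{eq_tele}, this proves
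\eqref{eq_block}. \eop

\section{Preliminaries for Proposition~\ref{prop2}}

For a thin tree the comparison \eqref{eq_children} with a full disc is too wasteful. We shall
use instead the random walk generated by the tree itself.

\subsection{A single multiplier}

\begin{lemma}\label{lem_single}
Fix a $(B,\rho)$-tree, let $B^{3/4}\le b<B$ and put $\gamma_0:=(\log B)/(4\tau)$. Let $\II$ be a
$b$-thick collection of words of length $n$. Then for $0\le j\le n$, $D\in\NN$ with
$D\rho^{n-j}\le1$, and $h\ge1$,
$$
\#\{w\in\II^{(j)}\;:\;\hgt(Dz_w)>h\}\ll h^{-\gamma_0}\,b^{-j}\,\#\II .
$$
The implied constant depends only on $B$, $\rho$ and $L$.
\end{lemma}

\pf Put $n':=n-j$ and $y:=D\rho^{n'}\le1$. For each word $w$ being counted there is a non-zero
integer pair $(m,r)$ with
$$
(mDx_w-r)^2+m^2y^2<y/h .
$$
Here $m=0$ is impossible, so we may take $m\ge1$. Then $\rho^{n'}\le m^2y<1/h$. Define the integer
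$l$ by $\rho^{l+1}<m^2y\le\rho^l$. We have $0\le l\le n'$, $\rho^{l+1}<1/h$ and
\begin{equation}\label{eq_near}
\Big|x_w-\frac r{Dm}\Big|<\frac{\rho^{n'}}{\sqrt{m^2y}}\ll\rho^{n'-l/2}.
\end{equation}
Fix $l$ and the prefix of $w$ in $\II^{(j+l)}$. By T1 and \eqref{eq_near}, this confines $r/(Dm)$
to an interval of length $O(\rho^{n'-l})$. Distinct numbers of this form with $m^2y\le\rho^l$ are
at least $\rho^{n'-l}$ apart, so $r/(Dm)$ takes $O(1)$ values. For each value, \eqref{eq_near}, T1
and T2 leave $O(1)$ choices for the prefix of $w$ of length $n'-\lceil l/2\rceil$. Hence there are
$O(B^{l/2})$ choices for $w$. By \eqref{eq_thick}, the total count is
$$
\ll\sum_{l\,:\,\rho^{l+1}<1/h}B^{l/2}\,b^{-j-l}\,\#\II\ \le\ b^{-j}\,\#\II
\sum_{l\,:\,\rho^{l+1}<1/h}B^{-l/4}\ \ll\ h^{-\gamma_0}\,b^{-j}\,\#\II .
$$
\eop

\subsection{The random walk on congruence covers}

Let $X_N:=\mathrm{SL}_2(\RR)/\Gamma_0(N)$. We equip it with the invariant probability measure and
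with the metric induced by a fixed right invariant Riemannian metric on $\mathrm{SL}_2(\RR)$. Let
$\|F\|_\Lip$ denote the larger of $\sup|F|$ and the Lipschitz constant of $F$. Put
$$
a(t):=\begin{pmatrix}t^{1/2}&0\\0&t^{-1/2}\end{pmatrix},\qquad
u(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
[x,y]:=a(1/y)\,u(x)\,\Gamma_0(N)\in X_N .
$$
For $d\mid N$ the formula
$$
\hgt_d\big(g\Gamma_0(N)\big):=\max_{\mathbf v\in\ZZ^2\setminus\{0\}}|g\,a(1/d)\mathbf v|^{-2},
$$
in which $|\cdot|$ is the Euclidean norm, defines a function on $X_N$. It is invariant under
$\mathrm{SO}(2)$ and satisfies
\begin{equation}\label{eq_htd}
\hgt_d([x,y])=\hgt\big(d(x+\ii y)\big).
\end{equation}
By \eqref{eq_cusp} it exceeds $h$ on a set of measure at most $1/h$. Its logarithm is Lipschitz,
with a constant independent of $d$ and $N$.

Fix a self-similar $(B,\rho)$-tree $(x_w)$ and let $g_v:=a(\rho^{-|v|})u(x_v)$. From
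$a(t)u(x)=u(tx)a(t)$ and \eqref{eq_ss} we get
\begin{equation}\label{eq_cocycle}
g_vg_w=g_{wv}\qquad\text{and}\qquad g_v[x,y]=[x+yx_v,\ y\rho^{|v|}].
\end{equation}
Thus the operators
$$
\cP^jF(\xi):=B^{-j}\sum_{|v|=j}F(g_v\xi)\qquad(\xi\in X_N)
$$
are the powers of a single Markov operator $\cP$.

\begin{lemma}\label{lem_walk}
There are $c,\Lambda>0$ such that the following hold for all $N,j\ge1$ and all bounded Lipschitz
functions $F:X_N\to\RR$.
\begin{itemize}
\item[\rm(i)] $\|\cP^jF\|_\Lip\le e^{\Lambda j}\|F\|_\Lip$.
\item[\rm(ii)] $\|\cP^jF-\langle F\rangle\|_2\ll e^{-cj}\|F\|_\Lip$.
\item[\rm(iii)] If $N=1$, then
$|\cP^jF(\xi)-\langle F\rangle|\ll\hgt_1(\xi)\,e^{-cj}\|F\|_\Lip$ for every $\xi\in X_1$.
\end{itemize}
All constants depend only on the tree.
\end{lemma}

\pf Part (i) holds because left multiplication by $g$ is $\|\mathrm{Ad}\,g\|$-Lipschitz.

Part (iii) is a case of \cite[Theorem~C]{BHZ}. That theorem concerns a finitely supported
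probability measure $\mu$ on $\{a(t)u(x)\}$ whose support is not simultaneously diagonalisable and
which satisfies $\int\log|g(1,0)^{\top}|\,d\mu(g)>0$. It states that for some $c>0$
$$
\int F(g\xi)\,d\mu^{*j}(g)=\langle F\rangle+
O\big(\mathrm{inj}(\xi)^{-1}\,\|F\|_{C^1}\,e^{-cj}\big)
$$
for all $\xi\in X_1$, all $j\ge1$ and all smooth $F$ with finite $C^1$ norm. Here $\mathrm{inj}$
is the injectivity radius. The uniform measure on the $g_v$ with $|v|=1$ satisfies the hypotheses,
since $\rho<1$ and $g_vg_{v'}^{-1}$ is a non-trivial unipotent for $v\ne v'$. The estimate passes
to Lipschitz functions by mollification. Finally $\mathrm{inj}(\xi)^{-1}\ll\hgt_1(\xi)$, because
$\xi$ has a representative $g$ with $\|g\|^2\ll\hgt_1(\xi)$.

An estimate of type (ii) is also used in \cite{BHZ}, but we need uniformity in $N$. We may assume
that $\langle F\rangle=0$. By the bound of Kim \& Sarnak, every irreducible constituent of the
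mean zero part of $L^2(X_N)$ has its $\mathrm{SO}(2)$-finite matrix coefficients in $L^4$. By
Cowling, Haagerup \& Howe \cite{CHH}, the matrix coefficient of two unit
$\mathrm{SO}(2)$-eigenvectors of mean zero is then bounded by $\Xi^{1/2}$. Here $\Xi$ is the
Harish-Chandra function, and $\Xi(u(x))\ll(1+|x|)^{-2/3}$. Expand $F=\sum_{k\in\ZZ}F^{[k]}$ into
$\mathrm{SO}(2)$-eigenvectors. The Cauchy--Schwarz inequality and Parseval's identity give
$\sum_k\|F^{[k]}\|_2\ll\|F\|_\Lip$. Hence, with an absolute implied constant,
$$
\Big|\int_{X_N}F(u(x)\xi)F(\xi)\,d\xi\Big|\ll(1+|x|)^{-1/3}\|F\|_\Lip^2 .
$$
For $|v|=|v'|=j$ we have $g_vg_{v'}^{-1}=u(\rho^{-j}(x_v-x_{v'}))$. Apart from a proportion at
most $B^{-j/2}$, the pairs $(v,v')$ differ within their first $\lceil j/2\rceil$ letters, and then
$\rho^{-j}|x_v-x_{v'}|\gg\rho^{-j/2}$. On expanding the square we obtain
$\|\cP^jF\|_2^2\ll(B^{-j/2}+\rho^{j/6})\|F\|_\Lip^2$, which proves (ii). \eop

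\section{Proof of Proposition~\ref{prop2}}

Let $c$ and $\Lambda$ be as in Lemma~\ref{lem_walk}, where we may suppose that $c\le\tau$. Let
$\gamma_0$ be as in Lemma~\ref{lem_single}. Since $B\rho\le1$, we have $\gamma_0\le\frac14$. Fix an
integer $Q\ge2(c+\Lambda)/c$ and put
$$
\beta:=\frac{c\gamma_0}{8Q^2},\qquad b_0:=\max\{B^{3/4},Be^{-\beta}\},\qquad
\varepsilon:=\frac{\gamma_0\beta}{2Q\tau}\le1,\qquad\gamma:=\frac{\gamma_0}2 .
$$
None of these depends on $\psi$. Implied constants below may depend on the tree and on $\psi$, but
on nothing else. Throughout, $z_w=\psi(x_w)+\ii\rho^{|w|}$.

Let $\II,n,D,N,\ell,A,h$ be as in the definition of the block property. Denote the left hand side
of \eqref{eq_block} by $\nu$, and put
$$
\eta:=\frac{\#A}h,\qquad J:=\Big\lfloor\frac{\ell}{2\tau}\Big\rfloor,\qquad
j_1:=\Big\lfloor\frac{\log(1/\eta)}{2\beta}\Big\rfloor .
$$
We must show that $\nu\ll\eta^\gamma$. If $j_1<1$, then $\eta\gg1$ and there is nothing to prove.
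So assume that $j_1\ge1$. Note that $J\le n/2$ and $D\rho^{n-J}\le1$, and that \eqref{eq_level}
gives
\begin{equation}\label{eq_N}
N\le e^{\gamma_0\beta(J+1)/Q}.
\end{equation}

\stage{1} Suppose first that $Qj_1\ge J+1$. Then by \eqref{eq_N}
$$
\#A\le N\le e^{\gamma_0\beta j_1}\le\eta^{-\gamma_0/2}\le h^{\gamma_0/2}.
$$
Since $\varepsilon\le1$, we have $dD\rho^n\le1$ for every $d\in A$. So Lemma~\ref{lem_single}, with
$j=0$, applies to each multiplier $dD$ and yields
$\nu\ll\#A\cdot h^{-\gamma_0}\le h^{-\gamma}\le\eta^\gamma$. From now on we assume that
$Qj_1\le J$.

\stage{2} We linearise $\psi$ over the last $J$ levels of the tree. Write each word $w$ with
$n-J\le|w|\le n$ as $w=\bar wv$, where $|\bar w|=n-J$, and put
$$
\xi_w:=g_v\big[D\psi(x_{\bar w}),\ D\psi'(x_{\bar w})\rho^{n-J}\big]\in X_N .
$$
By \eqref{eq_cocycle} and \eqref{eq_ss},
$$
\xi_w=\big[D\psi(x_{\bar w})+D\psi'(x_{\bar w})(x_w-x_{\bar w}),\ \
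D\psi'(x_{\bar w})\rho^{|w|}\big].
$$
By Taylor's theorem the first entry is $D\psi(x_w)+O(D\rho^{2(n-J)})$, and
$\rho^{2(n-J)}\le\rho^n\le\rho^{|w|}$. Also $\psi'(x_{\bar w})\asymp1$. Hence \eqref{eq_lip} and
\eqref{eq_htd} give
\begin{equation}\label{eq_compare}
\hgt_d(\xi_w)\asymp\hgt(dDz_w)\qquad(d\mid N).
\end{equation}
For $0\le j\le J$ and $F:X_N\to\RR$ we now define
$$
\Sigma_j(F):=\frac{B^j}{\#\II}\sum_{w\in\II^{(j)}}F(\xi_w).
$$
By \eqref{eq_thick}, the bound $B/b\le e^\beta$ and the identity $\xi_{wv}=g_v\xi_w$,
\begin{equation}\label{eq_Sigma2}
\Sigma_j(1)\le e^{\beta j},\qquad\text{and}\qquad\Sigma_j(F)\le\Sigma_{j'}(\cP^{j'-j}F)\quad
\text{if } F\ge0,\ j\le j'\le J .
\end{equation}
Let
$$
F_0:=\min\Big\{1,\ \Big(\log\big(C_1h^{-1}\max_{d\in A}\hgt_d\big)\Big)_+\Big\}.
$$
In view of \eqref{eq_compare}, we can fix the constant $C_1$ so large that $F_0(\xi_w)=1$ for every
word counted in \eqref{eq_block}. Then
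$$
\nu\le\Sigma_0(F_0),\qquad\langle F_0\rangle\ll\eta,\qquad\|F_0\|_\Lip\ll1 .
$$

\stage{3} As before, we repeatedly average and cut off the bulk. Smoothness is now lost at each
step, so the steps are made to grow geometrically. Put $j_0:=0$ and $j_i:=Q^{i-1}j_1$ for $i\ge1$.
Let $k\ge1$ be the largest index with $Qj_k\le J$, so that $j_k>J/Q^2$. For $1\le i\le k$ define
$$
F_i:=\big(\cP^{j_i-j_{i-1}}F_{i-1}-\langle F_{i-1}\rangle\big)_+ .
$$
Then $0\le F_i\le1$, and $\|F_i\|_\Lip\le e^{\Lambda j_i}\|F_0\|_\Lip$ by Lemma~\ref{lem_walk}(i).
Since $j_{i-1}\le j_i/Q$, Lemma~\ref{lem_walk}(ii) and the choice of $Q$ give
\begin{equation}\label{eq_mean}
\langle F_i\rangle\ll e^{-c(j_i-j_{i-1})+\Lambda j_{i-1}}\le e^{-cj_i/2}\qquad(1\le i\le k),
\end{equation}
with an implied constant independent of $i$. By \eqref{eq_Sigma2},
$$
\Sigma_{j_{i-1}}(F_{i-1})\le e^{\beta j_i}\langle F_{i-1}\rangle+\Sigma_{j_i}(F_i).
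$$
We sum over $1\le i\le k$ and use \eqref{eq_mean} together with $\beta Q\le c/4$. This gives
\begin{equation}\label{eq_tele2}
\nu\ \ll\ e^{\beta j_1}\eta+\sum_{i=1}^{k-1}e^{-cj_i/4}+\Sigma_{j_k}(F_k)\ \ll\
e^{\beta j_1}\eta+e^{-\beta j_1}+\Sigma_{j_k}(F_k).
\end{equation}

\stage{4} The mean of $F_k$ is so small that we can afford to project to $X_1$. Let $\tilde F$ be
the function on $X_1$ obtained by taking the maximum of $F_k$ over each fibre of $X_N\to X_1$. The
metric is right invariant and each fibre has at most $N^2$ points. Therefore
$$
\|\tilde F\|_\Lip\le\|F_k\|_\Lip\ll e^{\Lambda j_k},\qquad
\langle\tilde F\rangle\le N^2\langle F_k\rangle\ll e^{\beta J}e^{-cJ/(2Q^2)}\le e^{-2\beta J},
$$
where we used \eqref{eq_N} and \eqref{eq_mean}. Apply Lemma~\ref{lem_walk}(iii) to $\tilde F$. By
\eqref{eq_compare} and $j_k\le J/Q$, we obtain for every $w\in\II^{(J)}$
$$
\cP^{J-j_k}F_k(\xi_w)\ll e^{-2\beta J}+\hgt(Dz_w)\,e^{-cJ/2}.
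$$
If $\hgt(Dz_w)\le e^{cJ/4}$, the right hand side is $\ll e^{-2\beta J}$. By
Lemma~\ref{lem_single}, the number of remaining words in $\II^{(J)}$ is
$$
\ll e^{-\gamma_0cJ/4}\,b^{-J}\,\#\II\le e^{-2\beta J}\,b^{-J}\,\#\II ,
$$
and for these we use $F_k\le1$. It now follows from \eqref{eq_Sigma2} that
$$
\Sigma_{j_k}(F_k)\le\Sigma_J(\cP^{J-j_k}F_k)\ll e^{\beta J}e^{-2\beta J}\le e^{-\beta j_1}.
$$
Substituting this into \eqref{eq_tele2} and recalling the definition of $j_1$, we conclude that
$\nu\ll\eta^{1/2}\le\eta^\gamma$. This proves Proposition~\ref{prop2}, and completes the proofs of
Theorems~\ref{th1}--\ref{th3}. \eop

\section{Several primes and thin fractals}\label{sec_last}

\noindent$\bullet$ {\em An application to several primes.} The block property does not require
the multipliers to divide one another. This allows us to treat the product
$|q|_{p_1}\cdots|q|_{p_s}$ for distinct primes $p_1,\dots,p_s$. By Bugeaud, Haynes \& Velani
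\cite{BHV}, the corresponding set with weight $(\log q)^\lambda$ is Lebesgue null precisely when
$\lambda\le s+1$. Just as for one prime, a whole logarithm can be saved.

\begin{theorem}\label{th4}
Let $s\ge2$, let $p_1,\dots,p_s$ be distinct primes, and let $K\subset\RR$ be Ahlfors regular with
$\dim K>1-\frac{25}{32s}$. Then the set of $\alpha\in K$ such that
$$
\liminf_{q\to\infty}\ q\cdot(\log q)^s\cdot|q|_{p_1}\cdots|q|_{p_s}\cdot\|q\alpha\|>0
$$
has dimension $\dim K$.
\end{theorem}

\pf Fix $\gamma\in(1-1/s,1)$ with $1-\frac{25}{32}(1-\gamma)<\dim K$. By \S\ref{sec_trees} and
Proposition~\ref{prop1}, the set $K$ contains trees with the property $\mathbf P(b,\gamma)$ and
with $(\log b)/\tau$ arbitrarily close to $\dim K$. Fix such a tree. Define the shells by
\eqref{eq_shell} and the set $\cB(H)$ by \eqref{eq_badword}, now with
$$
\cS:=\{p_1^{k_1}\cdots p_s^{k_s}\;:\;k_1,\dots,k_s\ge0\},\qquad f(x):=(1+\log x)^s .
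$$
Let $\II$ be a $b$-thick collection of words of length $n\ge1$, let $T:=n\tau$ and let
$2^j\le T+1$. Tile the set $\ZZ_{\ge0}^s$ of exponents by cubes with
$$
\lambda_j:=1+\left\lfloor\frac{\varepsilon(2^j-1)}{\log(p_1\cdots p_s)}\right\rfloor\asymp2^j
$$
points on each side. Consider a cube that meets $W_j(T)$, and let $D\in\cS$ correspond to its
lowest corner. The elements of $W_j(T)$ in the cube have the form $dD$, where $d$ divides
$N:=(p_1\cdots p_s)^{\lambda_j-1}$. There are $O(2^{js})$ of them. Since $T-\log D\ge2^j-1$,
condition \eqref{eq_level} holds.

Once the position of a cube in the first $s-1$ coordinates is fixed, only $O(1)$ positions in the
last coordinate meet the shell. So $O(((T+1)/2^j)^{s-1})$ cubes meet $W_j(T)$, and
\eqref{eq_block} gives
$$
\frac{\#(\II\cap\cB(H))}{\#\II}\ \ll\ H^{-\gamma}\sum_{2^j\le T+1}
\Big(\frac{2^j}{T+1}\Big)^{s\gamma-(s-1)}\ \ll\ H^{-\gamma},
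$$
because $s\gamma>s-1$. For large $H$ we conclude as in \S\ref{sec_count}, using
Lemma~\ref{lem_cantor} and then Lemma~\ref{lem_dict} with
$m=q\,|q|_{p_1}\cdots|q|_{p_s}$. \eop

\noindent$\bullet$ {\em What about arbitrary thin fractals?} By \cite{BHNS}, the statement
{\bf[MW]} amounts to saying that $\mad_\DDD$ meets every Ahlfors regular set.
Theorems~\ref{th1} and~\ref{th2} leave open the general Ahlfors regular set of dimension at most
$39/64$. This number enters only through \eqref{eq_gap}. Under Selberg's eigenvalue conjecture the
same proof gives Theorem~\ref{th2} for $\dim K>1/2$, and Corollary~\ref{cor2} for
$\varepsilon<1/2$. It cannot go further, since the continuous spectrum of $Y_N$ begins at $1/4$. By
\S\ref{sec_deduce}, to establish {\bf[MW]} it would be enough to show that every $(B,\rho)$-tree
has the property $\mathbf P(b,\gamma)$ for some $b<B$ and some $\gamma>0$.

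\end{document}
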